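\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite,indentfirst}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Rc}{\check{\mathrm{R}}}

\begin{document}

\begin{center}
{\large Covering vertex models for quantum chains\\ with infinitely many local charges}
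\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Shastry found the covering vertex model of the Hubbard chain by an ansatz, and its $\mathrm{R}$-matrix is not of difference form. We prove that the existence of such a vertex model follows from the local conservation laws alone. Under a nondegeneracy condition, which the Hubbard model satisfies, every Hermitian nearest neighbour chain with an infinite commuting tower of local charges of the usual leading form comes from a regular solution of the Yang-Baxter equation, after grouping finitely many sites. The weights can be placed on an algebraic curve. The local dimension is arbitrary and no internal symmetry is assumed. When the matrix of couplings is invertible nothing has to be assumed about the charges: the chain is Yang-Baxter integrable if and only if it has infinitely many of them, and a single charge of long enough range already suffices.
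\end{abstract}

\centerline{Keywords: Hubbard Model, Yang-Baxter Equation, Local Conservation Laws}

\section{Introduction}

The one-dimensional Hubbard model, written in terms of two commuting sets of Pauli matrices, has the Hamiltonian
\begin{equation}
\label{HUB}
H=\sum_{j}\Big(\sigma^{+}_{j}\sigma^{-}_{j+1}+\sigma^{-}_{j}\sigma^{+}_{j+1}
+\tau^{+}_{j}\tau^{-}_{j+1}+\tau^{-}_{j}\tau^{+}_{j+1}
+\frac{\mathrm{U}}{4}\sigma^{z}_{j}\tau^{z}_{j}\Big).
\end{equation}
Lieb and Wu solved it by the Bethe ansatz in 1968 \cite{LW}. Eighteen years later Shastry found a higher conserved operator and used it to guess a vertex model whose transfer matrix generates (\ref{HUB}) \cite{SHA}. In braid form his $\mathrm{R}$-matrix is a regular solution of the Yang-Baxter equation,
\begin{equation}
\label{YBE}
\Rc_{12}(v,w)\Rc_{23}(u,w)\Rc_{12}(u,v)=\Rc_{23}(u,v)\Rc_{12}(u,w)\Rc_{23}(v,w),
\qquad \Rc(u,u)=1,
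\end{equation}
and the Lax operator is $\Rc(u,0)$ multiplied by the permutator. Martins \cite{MAR} showed that the Lax weights run over an elliptic curve while those of the $\mathrm{R}$-matrix fill an Abelian surface. This explains why $\Rc$ does not depend on $u-v$ alone. He also described the general scheme in which a solvable model is encoded by two algebraic varieties, one for the Lax operator and one for the $\mathrm{R}$-matrix.

It is natural to ask whether this scheme captures the integrable chains. A solution of (\ref{YBE}) produces a tower of commuting local charges \cite{LUS}. The converse question is whether a chain with such a tower must have a covering vertex model.

For $\mathrm{R}$-matrices of difference form there is now a criterion. Reshetikhin's condition \cite{KS}, the conservation of the total energy current, was shown by Hokkyo to generate a tower of charges \cite{HOK2}, and by Sanatani, Shiraishi and Ishii to produce an $\mathrm{R}$-matrix \cite{SSI}. The Hubbard chain violates this condition. To include it, Grabowski and Mathieu proposed the existence of a three-site charge as a conjectural test \cite{GM}. De Leeuw et al.\ classified families of Hamiltonians passing a test of this kind, found their $\mathrm{R}$-matrices case by case, and asked which algebraic varieties describe the integrable models \cite{LEE}. In the other direction, the existence of a long charge has been reduced to three-site necessary conditions by Hokkyo \cite{HOK1}, and for isotropic chains by Shiraishi and Yamaguchi \cite{SY}. To our knowledge none of these works derives the Yang-Baxter equation from a general tower of charges. That is the purpose of this paper.

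We consider an infinite chain with local space $V=\C^n$, $n\geq2$. Let $\fg$ be the space of traceless matrices and put
\begin{equation}
\cT_0=\fg,\qquad \cT_a=\fg\otimes\End(V)^{\otimes(a-1)}\otimes\fg\quad(a\geq1).
\end{equation}
Let $\cL$ be the Lie algebra of translation invariant sums $Q=\sum_jq_j$ of finitely supported operators, modulo constants. Each $Q$ has a unique density $q=\sum_aq^{(a)}$, where $q^{(a)}\in\cT_a$ and $q_j^{(a)}$ acts on the sites $j,\dots,j+a$. The largest $a$ that occurs is the \emph{degree} of $Q$, and the corresponding $q^{(a)}$ is its \emph{leading term}. The elements of degree at most $a$ form a finite-dimensional space $\cL_a$. Leading terms are multiplied by overlapping them on one site,
\begin{equation}
\label{PROD}
x\circ y=[x_{0,\dots,a}\,,\,y_{a,\dots,a+b}]\in\cT_{a+b},\qquad x\in\cT_a,\ y\in\cT_b .
\end{equation}
By the Jacobi identity $\cT=\bigoplus_{a\geq1}\cT_a$ is an associative algebra. All products and powers of leading terms below are taken in this algebra.

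The Hamiltonian $H$ has degree one, with leading term $h\in\fg\otimes\fg$ and an arbitrary one-site term. A \emph{charge} is an element of $\cL$ commuting with $H$. A charge of degree $b\geq1$ is \emph{standard} if its leading term is a multiple of
\begin{equation}
h^b=[h_{01},[h_{12},\dots,h_{b-1,b}]\cdots].
\end{equation}
This is the form of the charges generated by a solution of (\ref{YBE}) on $V\otimes V$. Following \cite{HOK1}, we call $H$ \emph{injective} if the maps
\begin{equation}
\label{INJ}
\lambda(z)=[h,1\otimes z],\qquad\rho(z)=[z\otimes1,h]
\end{equation}
are injective on $\fg$. The Hubbard chain is injective because $\sigma^\pm,\tau^\pm$ generate all $4\times4$ matrices. Its charges are given explicitly in \cite{FUK}.

Let us group $N$ consecutive sites into one site $W=V^{\otimes N}$, as is done for chains of medium range \cite{GP}. We say that $H$ has a \emph{covering vertex model of block size $N$} if there is a solution $\Rc(u,v)\in\End(W\otimes W)$ of (\ref{YBE}), holomorphic near the origin, such that up to a constant
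\begin{equation}
\label{COV}
H=\sum_J\partial_u\Rc_{J,J+1}(u,0)\big|_{u=0},
\end{equation}
where $J$ labels the blocks. Then $H$ is the logarithmic derivative of a family of commuting transfer matrices.

\begin{theorem}
\label{TH1}
Let $H$ be Hermitian and injective, and suppose that it has mutually commuting Hermitian standard charges of arbitrarily large degree. Then $H$ has a covering vertex model of some block size $N$. Its $\mathrm{R}$-matrix can be chosen rational on $\mathrm{C}\times\mathrm{C}$, where $\mathrm{C}$ is an algebraic curve with local coordinate $u$.
\end{theorem}

The degrees of the given charges may be arbitrarily sparse. The grouping of sites cannot be omitted, as an example in Appendix B shows.

For a generic coupling the conditions on the charges are automatic. We call an injective $H$ \emph{primitive} if $h\circ x=y\circ h$ with $x,y\in\cT_1$ forces $x=y\in\C h$. This holds whenever $h$ is invertible as a matrix of size $n^2-1$, see Appendix B.

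\begin{theorem}
\label{TH2}
For each $n$ there is an integer $m_0(n)$ such that the following are equivalent for every primitive Hermitian $H$:
\begin{itemize}
\item[(a)] $H$ has infinitely many linearly independent charges;
\item[(b)] $H$ has a charge of degree at least $m_0(n)$;
\item[(c)] $H$ has charges of all positive degrees, with at most $n^4-n^2$ exceptions;
\item[(d)] $H$ has a covering vertex model of some block size.
\end{itemize}
The block size can be taken equal to one if and only if there are no exceptions in (c).
\end{theorem}

The paper is organized as follows. In section \ref{SEC2} we let the charges act on the left end of local operators, where they multiply like differential operators. In section \ref{SEC3} we extract roots of long charges and prove that the powers of these roots remain local. Section \ref{SEC4} builds the Lax operator and the $\mathrm{R}$-matrix, and section \ref{SEC5} proves Theorem \ref{TH2}. Section \ref{SEC6} contains our conclusions. A commutativity argument and the examples are given in two appendices.

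\section{Local charges as filtered operators}
\label{SEC2}

Let $M$ be the space of traceless finitely supported operators, and let $M_s$ consist of those supported on the sites $\geq s$. The quotient $M_s/M_{s+1}$ is the tensor product of $\fg$, placed at $s$, with the local operators on the sites $>s$. Define
\begin{equation}
\cE_k=\{X\in\End(M):\ XM_s\subset M_{s-k}\ \text{for all }s\},\qquad\cE=\bigcup_{k\in\mathbb{Z}}\cE_k .
\end{equation}
This is a filtered associative algebra with $\bigcap_k\cE_k=0$. The \emph{order} of $X$ is the least $k$ with $X\in\cE_k$. It measures how far $X$ can move the left end of an operator. The class of $X\in\cE_k$ modulo $\cE_{k-1}$ is its \emph{symbol} $\sigma_k(X)$.

\begin{lemma}
\label{LEM1}
(i) We have $\ad\cL_a\subset\cE_a$. If $Q$ has degree $a\geq1$, then $\ad Q$ has order exactly $a$. Sending leading terms to symbols embeds $\cT$ as a subalgebra of $\operatorname{gr}\cE$.

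(ii) If $Q\in\cL_a$ and $Q'\in\cL_b$, then
\begin{equation}
\label{MULT}
\ad Q\,\ad Q'\in\ad\cL_{a+b}+\cE_{\max(a,b)} .
\end{equation}
\end{lemma}

\begin{proof}
(i) Let $A\in M_s$. Only the $q_j$ with $j\geq s-a$ can fail to commute with $A$. For $a\geq1$ we have $[Q,A]\equiv[q^{(a)}_{s-a},A]$ modulo $M_{s-a+1}$. Thus the symbol is multiplication by $q^{(a)}$ in the sense of (\ref{PROD}). It is nonzero if $q^{(a)}\neq0$, because $\fg$ has trivial centre. Compatibility with products is the Jacobi identity.

(ii) Put $c=\max(a,b)$ and $Q''=\sum_{i<j}[q_i,q'_j]\in\cL_{a+b}$. For $A\in M_s$ we compare
\[
\sum_{i}\sum_{j\geq s-b}[q_i,[q'_j,A]]\qquad\text{and}\qquad\sum_{i<j}[[q_i,q'_j],A].
\]
In both sums the terms with $i\geq s-c$ lie in $M_{s-c}$. If $i<s-c$, then $q_i$ commutes with $A$, so $[[q_i,q'_j],A]=[q_i,[q'_j,A]]$. This vanishes unless $j\geq s-b$, in which case $i<j$. The remaining terms of the two sums therefore agree, and $\ad Q\ad Q'-\ad Q''\in\cE_c$.
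\end{proof}

From now on $H$ is injective and we omit the sign $\circ$. The next lemma is essentially contained in \cite{HOK1}.

\begin{lemma}
\label{LEM2}
If $x,y\in\cT_a$, $a\geq2$, and $xh=hy$, then $x=hz$ and $y=zh$ for some $z\in\cT_{a-1}$.
\end{lemma}

\begin{proof}
The tensor $xh=hy$ has $a+2\geq4$ factors. In the first two it lies in $\lambda(\fg)$, and in the last two it lies in $\rho(\fg)$. Hence it belongs to $\lambda(\fg)\otimes\End(V)^{\otimes(a-2)}\otimes\rho(\fg)$, that is, it equals $hzh$ with $z\in\cT_{a-1}$. Injectivity lets us cancel $h$ on either side.
\end{proof}

Put $D=\ad H$. Its symbol $h$ acts injectively on each $M_s/M_{s+1}$, so $\ord(DX)=\ord X+1$ for all $X\in\cE$. We may therefore form the fractions $D^{-m}X$, with $D^{-m}X=D^{-m-1}(DX)$, and give them the order $\ord X-m$. Let $\hE$ be the completion of this vector space with respect to the order. Let $\cB\subset\hE$ be the closure of the set of fractions whose numerator commutes with $D$. We write $\hE_k$ and $\cB_k$ for the elements of order at most $k$.

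For $Y$ commuting with $D$ we put $(D^{-m}Y)(D^{-m'}X)=D^{-m-m'}YX$. This makes $\cB$ a complete filtered algebra in which $D$ is central and invertible. It contains $\ad Q$ for every charge $Q$. The space $\hE$ is a filtered bimodule, with $\cB$ acting on the left and $\cE$ on the right, and only these products will be used. Left multiplication by $h$ is bijective on $\operatorname{gr}\hE$, and $\cT\subset\operatorname{gr}\cE\subset\operatorname{gr}\hE$.

\begin{lemma}
\label{LEM3}
Let $r\in\operatorname{gr}_k\hE$ with $k\geq1$. If $hr-rh\in\cT$ and $h^mr\in\cT$ for some $m\geq0$, then $r\in\cT$.
\end{lemma}

\begin{proof}
The first hypothesis is inherited by $h^{m-1}r$, so by induction it is enough to treat $m=1$. Then $x=hr$ and $y=rh$ belong to $\cT_{k+1}$ and satisfy $xh=hy$. Lemma \ref{LEM2} gives $hr=hz$ with $z\in\cT_k$, and so $r=z$.
\end{proof}

\section{Root extraction and formal symmetries}
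\label{SEC3}

We now take fractional powers of charges. The idea goes back to Schur's work on commuting differential operators \cite{SCH} and to the formal symmetries of classical evolution equations \cite{MSS}. What has to be proved here is that the powers are again given by local densities.

For $k\geq0$ let
\begin{equation}
\Lambda_k=\ad\cL+\hE_k .
\end{equation}
By Lemma \ref{LEM1}(i),
\begin{equation}
\label{SYMB}
X\in\Lambda_k\cap\hE_m,\quad m>k\quad\Longrightarrow\quad\sigma_m(X)\in\cT_m .
\end{equation}
For $a\geq j\geq1$ let
\begin{equation}
\cS^j_a=\cB_a\cap\Lambda_{a-j}.
\end{equation}
These are the elements of $\cB_a$ whose top $j$ layers are local. An element of $\cB_a$ with symbol $h^a$ is called \emph{monic}.

\begin{lemma}
\label{LEM4}
Let $a,b\geq j\geq1$ and $X\in\cB_a$.
\begin{itemize}
\item[(i)] $\cS^j_a\,\cS^j_b\subset\cS^j_{a+b}$.
\item[(ii)] If $Y\in\cS^j_b$ is monic and $YX$ or $XY$ lies in $\cS^j_{a+b}$, then $X\in\cS^j_a$.
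\item[(iii)] If $X$ is monic and $X^m\in\cS^j_{am}$ for some $m\geq1$, then $X\in\cS^j_a$.
\end{itemize}
\end{lemma}

\begin{proof}
If $X=\ad Q+R$ and $Y=\ad Q'+R'$, then
\begin{equation}
\label{EXP}
XY=\ad Q\ad Q'+R\ad Q'+XR' .
\end{equation}
Since $\max(a,b)\leq a+b-j$, statement (i) follows from (\ref{MULT}).

For (ii) and (iii) suppose that $X=\ad Q+R$ with $Q\in\cL_a$ and $R\in\hE_k$, where $a-j<k\leq a$. In (ii) we start with $Q=0$ and $k=a$. In (iii) we start with any $Q$ of leading term $h^a$ and $k=a-1$, and there is nothing to prove if $j=1$. It is enough to show that $r=\sigma_k(R)$ lies in $\cT$, because then $r$ can be absorbed in $Q$ and $k$ decreases by one.

Since $X$ commutes with $D$, we have $DR-RD=-\ad[H,Q]$. By (\ref{SYMB}), $hr-rh\in\cT$. Consequently
\begin{equation}
\label{MOVE}
h^irh^{i'}\equiv h^{i+i'}r\pmod{\cT}\qquad(i,i'\geq0).
\end{equation}

In case (ii) write $Y=\ad Q'+R'$ with $R'\in\hE_{b-j}$. If $YX\in\cS^j_{a+b}$, then $YR=YX-Y\ad Q$ lies in $\Lambda_{a+b-j}$ by (\ref{MULT}). Since $b+k>a+b-j$, we get $h^br\in\cT$ from (\ref{SYMB}). If $XY\in\cS^j_{a+b}$, then (\ref{EXP}) gives $R\ad Q'\in\Lambda_{a+b-j}$. Hence $rh^b\in\cT$, and again $h^br\in\cT$.

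In case (iii) repeated use of (\ref{MULT}) gives $(\ad Q)^m\in\Lambda_{am-a}$. Therefore
\[
X^m-(\ad Q)^m=\sum_{i=0}^{m-1}X^iR\,(\ad Q)^{m-1-i}\in\Lambda_{am-j}.
\]
Its symbol in degree $a(m-1)+k$ lies in $\cT$ by (\ref{SYMB}). By (\ref{MOVE}) this symbol is congruent to $m\,h^{a(m-1)}r$.

In every case Lemma \ref{LEM3} now gives $r\in\cT$.
\end{proof}

Let $P$ be a standard charge of degree $b$, rescaled to have leading term $h^b$. The binomial series defines a monic element
\begin{equation}
\label{ROOT}
T_P=D\,\big(D^{-b}\ad P\big)^{1/b}\in\cB_1,\qquad T_P^{\,b}=\ad P .
\end{equation}
For $j\leq b$ we have $\ad P\in\cS^j_b$. Since $(T_P^{\,a})^b=(\ad P)^a$, parts (i) and (iii) of the lemma give
\begin{equation}
\label{POW}
T_P^{\,a}\in\cS^j_a\qquad\text{for }1\leq j\leq\min(a,b).
\end{equation}

\begin{corollary}
\label{COR}
If an injective $H$ has a standard charge of degree $b$, then for every $1\leq a\leq b$ there is $Q_a\in\cL_a$ with leading term $h^a$ and $[H,Q_a]\in\cL_1$.
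\end{corollary}

\begin{proof}
Taking $j=a$ in (\ref{POW}) gives $T_P^{\,a}=\ad Q_a+R$ with $R\in\hE_0$. Then $\ad[H,Q_a]=RD-DR$ has order at most one.
\end{proof}

For primitive chains the case $a=2$ is the necessary condition of \cite{HOK1}.

In the rest of this section $H$ has standard charges of unbounded degree. We first extend the definition of $\cS^j_a$ to all integers $a$. For $X\in\cB_a$ consider the conditions $YX\in\cS^j_{a+b}$ and $XY\in\cS^j_{a+b}$, where $Y\in\cS^j_b$ is monic, $b\geq j$ and $a+b\geq j$. They are equivalent to each other and independent of $Y$. Indeed, if $Y'$ is another such element, we form $YXY'$ by Lemma \ref{LEM4}(i) and cancel either outer factor by Lemma \ref{LEM4}(ii). For $a\geq j$ they say that $X\in\cS^j_a$, and we take them as the definition in general.

These spaces have the following properties.
\begin{itemize}
\item[(S1)] $\cS^j_a$ contains $\cB_{a-j}$ as a subspace of finite codimension, and $\cS^{j+1}_a\subset\cS^j_a=\cS^{j+1}_{a+1}\cap\cB_a$. To see this take $Y=\ad P$ with $b$ large. The condition reads $YX\in\Lambda_{a+b-j}$, and $\cS^j_a/\cB_{a-j}$ embeds in $\cL_{a+b}/\cL_{a+b-j}$.
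\item[(S2)] $\cS^j_a\cS^j_{a'}\subset\cS^j_{a+a'}$, and the inverse of a monic $X\in\cS^j_a$ lies in $\cS^j_{-a}$. For the product we cancel the last factor in $(YX)(X'Y)$. For the inverse we use $X^{-1}(XY)=Y$.
\item[(S3)] If $Q\in\cL_g$ is a charge, then $[\ad Q,\cS^j_a]\subset\cS^j_{a+g}$. For $a\geq j$ this holds because $\ad\cL$ is a Lie algebra. The general case follows from (S2) and $Y[\ad Q,X]=[\ad Q,YX]-[\ad Q,Y]X$.
\end{itemize}
Put $\cS_a=\bigcap_j\cS^j_a$. We call $\cS=\bigcup_a\cS_a$ the algebra of \emph{formal symmetries}. The subspaces $\cS\cap\cB_a=\cS_a$ are closed, and taking $j=a$ shows that
\begin{equation}
\label{LOC}
\cS\subset\Lambda_0 .
\end{equation}

\begin{lemma}
\label{LEM5}
Let $\cV\subset\cB$ be a closed subspace. If $x\in\sigma_a(\cV\cap\cS^j_a)$ for every $j$, then $x\in\sigma_a(\cV\cap\cS_a)$.
\end{lemma}

\begin{proof}
The elements of $\cV\cap\cS^j_a$ with symbol $x$, taken modulo $\cB_{a-j}$, form a nonempty affine space of finite dimension. These spaces form an inverse system. Its limit is nonempty, since decreasing chains of affine subspaces stabilize. A point of the limit is a Cauchy sequence in $\cV$, and it converges to the required element.
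\end{proof}

By (\ref{POW}), $T_P\ad P=T_P^{\,b+1}\in\cS^b_{b+1}$, so $T_P\in\cS^b_1$. Lemma \ref{LEM5} therefore gives a monic formal symmetry
\begin{equation}
\label{TEE}
t\in\cS_1 .
\end{equation}
It can be chosen in any closed subalgebra of $\cB$ that contains $D^{\pm1}$ and $\ad P$ for standard charges $P$ of unbounded degree.

Now assume the hypotheses of Theorem \ref{TH1}. Let $\fa\subset\cL$ be maximal among the abelian subalgebras that are closed under the adjoint and contain $H$ and the given charges. Let $\cA\subset\cB$ be the closed subalgebra generated by $D^{-1}$ and $\ad\fa$. It is commutative, and we choose $t\in\cA$. By (\ref{LOC}) every polynomial in $t$ is represented, up to order zero, by an element of $\cL$. Finitely many linear conditions put this element in $\fa$.

\begin{proposition}
\label{PROP}
The space $\Pi=\{f\in\xi\,\C[\xi]:\ f(t)\in\ad\fa+\cB_0\}$ has finite codimension in $\xi\,\C[\xi]$.
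\end{proposition}

The proof is in Appendix A. It is the only step towards Theorem \ref{TH1} that uses Hermiticity. Note that $\xi\in\Pi$, because $t-D\in\cB_0$.

\section{Lax operator and $\mathrm{R}$-matrix}
\label{SEC4}

We prove Theorem \ref{TH1} in four steps. The spectral parameters are formal variables until the last one.

\subsection{A symmetry of bounded order}

Choose $N\geq1$ such that
\begin{equation}
\label{ENN}
\Pi+\operatorname{span}(\xi,\dots,\xi^N)=\xi\,\C[\xi].
\end{equation}
We look for polynomials $F_k\in\operatorname{span}(\xi,\dots,\xi^N)$ such that
\begin{equation}
F(u,\xi)=1+u\xi+\sum_{k\geq2}u^kF_k(\xi)=\exp\Big(\sum_{k\geq1}u^kf_k(\xi)\Big),\qquad f_k\in\Pi .
\end{equation}
Here $f_1=\xi$, and $f_k-F_k\in\xi\,\C[\xi]$ depends only on $F_2,\dots,F_{k-1}$. By (\ref{ENN}) the $F_k$ can be chosen one after another.

Take $Q_k\in\fa$ with $\ad Q_k=f_k(t)+\delta_k$ and $\delta_k\in\cA\cap\cB_0$, and in particular $Q_1=H$. Since $\cA$ is commutative,
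\begin{equation}
\label{ALPHA}
\alpha(u):=\exp\Big(\sum_{k\geq1}u^k\ad Q_k\Big)=F(u,t)\,\exp\Big(\sum_{k\geq1}u^k\delta_k\Big).
\end{equation}
The first expression shows that $\alpha(u)$ is a formal automorphism of the algebra of local operators and that it commutes with $\alpha(v)$. The second shows that \emph{every} Taylor coefficient of $\alpha(u)$ has order at most $N$.

We now group the sites into blocks of size $N$. For the rest of this section sites, degrees and orders refer to the blocked chain. On that chain all coefficients of $\alpha(u)$ have order at most one.

\subsection{The Lax operator}

A \emph{gate} is a formal series $\Gamma$, in one or several variables, with coefficients in $\End(W^{\otimes(r+1)})$ and constant term $1$. Let $\Gamma_j$ be its copy on the sites $j,\dots,j+r$, and put
\begin{equation}
\alpha_\Gamma(A)=\lim_{m\to\infty}(\Gamma_m\cdots\Gamma_{-m})\,A\,(\Gamma_m\cdots\Gamma_{-m})^{-1}.
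\end{equation}
In the Baker-Campbell-Hausdorff expansion of the product only connected clusters of gates contribute. Hence each coefficient stabilizes, and $\alpha_\Gamma=\exp(\ad Q_\Gamma)$ for a series $Q_\Gamma$ with coefficients in $\cL$, as in \cite{LUS}. We need three properties.
\begin{itemize}
\item[(G1)] If two gates first differ in total power $k$ of the variables, by $y$, then their automorphisms agree below that power and differ there by $\ad\sum_jy_j$.
\item[(G2)] If $S$ is a gate on $r$ sites, then replacing $\Gamma$ by $(1\otimes S)\Gamma(S\otimes1)^{-1}$ does not change $\alpha_\Gamma$. Indeed, the factors $S$ cancel except at the two ends of the product.
\item[(G3)] If $r=1$, all coefficients of $\alpha_\Gamma$ have order at most one. Indeed, for $A\in M_s$ the gates with $j<s-1$ act first and commute with $A$.
\end{itemize}

We claim that $\alpha(u)=\alpha_{g(u)}$ for a two-site gate $g(u)$. Suppose that this has been arranged modulo $u^k$. The coefficient of $u^k$ in $\alpha(u)-\alpha_{g(u)}$ is then $\ad Q$ for some $Q\in\cL$. It has order at most one by (G3), so $Q\in\cL_1$ by Lemma \ref{LEM1}. By (G1), adding $u^k$ times the density of $Q$ to $g$ gives agreement modulo $u^{k+1}$. This proves the claim. The coefficient of $u$ in $g(u)$ is a traceless two-site density of $H$.

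\subsection{The Yang-Baxter equation}

Reordering gates with disjoint supports shows that $\alpha_{g(u)}\alpha_{g(v)}$ is the automorphism of the three-site gate $g_{12}(u)g_{23}(v)$. Since $\alpha(u)$ and $\alpha(v)$ commute, this gate and $g_{12}(v)g_{23}(u)$ define the same automorphism. We claim that there is a two-site gate $S(u,v)$ with
\begin{equation}
\label{RLL}
g_{12}(v)g_{23}(u)\,S_{12}(u,v)=S_{23}(u,v)\,g_{12}(u)g_{23}(v).
\end{equation}
This is a formal version of the uniqueness of matrix product representations \cite{MPS}.

Suppose that $g_{12}(v)g_{23}(u)-S_{23}\,g_{12}(u)g_{23}(v)S_{12}^{-1}$ starts with a homogeneous term $y$ of total power $k$. By (G1) and (G2), $\sum_jy_j=0$ in $\cL$. The two gates have equal determinants, so $y$ is traceless. Decomposing $y$ into translates of elements of $\cT_0$, $\cT_1$ and $\cT_2$, we conclude that $y=s_{23}-s_{12}$ for a two-site operator $s$. Adding $s$ to $S$ removes $y$, and (\ref{RLL}) follows by induction.

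Next put $\Gamma(u,v,w)=g_{12}(u)g_{23}(v)g_{34}(w)$, and let $X$ and $X'$ be the two sides of the Yang-Baxter equation with $S$ in place of $\Rc$. Applying (\ref{RLL}) three times gives
\[
\Gamma(w,v,u)X_{123}=X_{234}\Gamma(u,v,w),
\]
and the same relation for $X'$. Thus $Y=X^{-1}X'$ satisfies $\Gamma(u,v,w)Y_{123}=Y_{234}\Gamma(u,v,w)$, and so does its traceless part. The lowest term $y$ of that part would obey $y_{123}=y_{234}$, which forces $y$ to be scalar and hence zero. So $Y$ is scalar. As $\det Y=1$ and $Y$ has constant term $1$, we get $Y=1$. Therefore $S$ satisfies the Yang-Baxter equation.

\subsection{The spectral curve}

It remains to pass from formal series to algebraic functions. As in \cite{MAR}, we regard (\ref{RLL}) as a linear system for the $\mathrm{R}$-matrix in terms of two Lax operators $A,B\in\End(W\otimes W)$,
\begin{equation}
\label{LIN}
B_{12}A_{23}S_{12}=S_{23}A_{12}B_{23},\qquad\operatorname{tr}S=(\dim W)^2 .
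\end{equation}
For $A=B=1$ its only solution is $S=1$. Choose a square subsystem that is invertible at this point and call its solution $\phi(A,B)$. This rational function is regular at $(1,1)$, and near that point any solution of (\ref{LIN}) equals $\phi(A,B)$. In particular $\phi(A,A)=1$ and $\phi(A,1)$ is proportional to $A$. After a scalar normalization we also have $S(u,v)=\phi(g(u),g(v))$.

Let $\mathrm{X}\subset\End(W\otimes W)$ be the variety defined by all polynomials that vanish on the series $g(u)$. Its coordinate ring embeds in $\C[[u]]$, so that of $\mathrm{X}^3$ embeds in $\C[[u,v,w]]$. Hence $\phi$ satisfies the Yang-Baxter equation identically on $\mathrm{X}^3$ near $(1,1,1)$.

Artin's approximation theorem \cite{ART} states that a formal power series solution of a polynomial system agrees, to any prescribed order, with a solution in algebraic power series. So there is an algebraic, and therefore convergent, arc $\tilde g(u)$ in $\mathrm{X}$ with $\tilde g\equiv g$ modulo $u^2$. Then
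\begin{equation}
\Rc(u,v)=\phi\big(\tilde g(u),\tilde g(v)\big)
\end{equation}
satisfies (\ref{YBE}) and (\ref{COV}). It is rational on $\mathrm{C}\times\mathrm{C}$, where $\mathrm{C}$ is the curve whose function field is generated by $u$ and the entries of $\tilde g(u)$. This proves Theorem \ref{TH1}. \qed

\section{The variety of integrable Hamiltonians}
\label{SEC5}

In this section we prove Theorem \ref{TH2}. We first note that for primitive $H$ and any sequence $x_j\in\cT_a$, $a\geq1$,
\begin{equation}
\label{PRIM}
hx_{j+1}=x_jh\ \text{ for all }j\in\mathbb{Z}\quad\Longrightarrow\quad x_j=c\,h^a\ \text{ with $c$ independent of $j$}.
\end{equation}
For $a=1$ this is the definition. For $a\geq2$ Lemma \ref{LEM2} gives $x_j=hz_j$ and $x_{j+1}=z_jh$, so $hz_{j+1}=z_jh$ and we use induction. In particular every charge of positive degree is standard.

\medskip\noindent
{\it Equivalence of (a), (b) and (c).} The implications (c)$\Rightarrow$(a)$\Rightarrow$(b) are clear for any value of $m_0$. The primitive Hamiltonians, Hermitian or not, form a Zariski open set $\cU\subset\cL_1$. For $H\in\cU$ let
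\begin{equation}
K_b(H)=\{Q\in\cL_b:\ [H,Q]\in\cL_1\}/\cL_0 .
\end{equation}
By (\ref{PRIM}) the leading terms of its elements are multiples of powers of $h$. Hence $\dim K_b(H)\leq b$, with equality exactly when all degrees $1,\dots,b$ occur. The sets
\begin{equation}
\cU_b=\{H\in\cU:\ \dim K_b(H)\geq b\}
\end{equation}
therefore decrease with $b$. They are closed in $\cU$, being defined by the vanishing of minors. By Hilbert's basis theorem they coincide for all $b\geq m_0(n)$, and this defines $m_0(n)$.

If (b) holds, Corollary \ref{COR} gives $H\in\cU_{m_0}$, so $H$ lies in every $\cU_b$. We obtain $Q_a$ of every degree $a\geq1$ with $[H,Q_a]\in\cL_1$. There is a charge of degree $a$ whenever $[H,Q_a]$ depends linearly on the earlier commutators. This fails for at most $\dim\cL_1=n^4-n^2$ values of $a$, which is (c).

\medskip\noindent
{\it Proof that (a) implies (d).} We have to produce commuting charges. Let $t$ be as in (\ref{TEE}). If $X\in\cB\cap\Lambda_0$ has order $k\geq1$, its symbol lies in $\cT_k$ and commutes with $h$. It is thus a multiple of $h^k$, and can be removed by subtracting a multiple of $t^k$. Every charge $Q$ of degree $a$ therefore satisfies
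\begin{equation}
\label{POLY}
\ad Q\in f(t)+\cB_0
\end{equation}
for a polynomial $f$ of degree $a$. Polynomials in $t$ commute, so the commutator of charges of degrees $a$ and $a'$ has degree at most $\max(a,a')$. The charges in $\cL_a$ thus form a Lie algebra $\fc_a$. It is closed under the adjoint, and $\dim\fc_a/\fc_{a-1}\leq1$ for $a\geq1$.

Let $\langle Q,Q'\rangle$ be the normalized trace of $Q^\dagger Q'$ per site on a long ring, computed with traceless densities. This form on $\cL$ is positive definite and satisfies
\begin{equation}
\label{FORM}
\langle[G,Q],Q'\rangle=\langle Q,[G^\dagger,Q']\rangle .
\end{equation}
Whenever $\fc_a\neq\fc_{a-1}$, choose a nonzero Hermitian $P_a\in\fc_a$ orthogonal to $\fc_{a-1}$. For $Q\in\fc_{a-1}$ the element $[Q,P_a]\in\fc_a$ is orthogonal to both $\fc_{a-1}$ and $P_a$ by (\ref{FORM}), so it vanishes. Hence the $P_a$ commute, and Theorem \ref{TH1} gives (d).

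Relation (\ref{POLY}) also holds for the element $t\in\cA$ used in that theorem. So $\Pi$ contains a polynomial of each positive degree in which there is a charge. If there are no exceptions in (c), then (\ref{ENN}) holds with $N=1$. Otherwise it holds with $N$ equal to the largest exception.

\medskip\noindent
{\it Proof that (d) implies (a).} Put $g(u)=\Rc(u,0)$ and write $\alpha_{g(u)}=\exp(\sum_ku^k\ad Q_k)$, so that $Q_1=H$. Equation (\ref{YBE}) at $w=0$ is (\ref{RLL}), and by (G2) the automorphisms $\alpha_{g(u)}$ commute. Thus the $Q_k$ commute with $H$. On the original chain they are $N$-periodic. If $Q_k$ has degree $a_k\geq1$, then by (\ref{PRIM}) its leading term is $c_kh^{a_k}$ at every position. Averaging over translations gives a charge of the same degree.

Suppose that the degrees $a_k$ are bounded. Then $s=\max_k a_k/k\geq1$ is attained on a finite set $I$. Write
\[
\exp\Big(\sum_{k\in I}c_ku^k\Big)=\sum_me_mu^m .
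\]
Whenever $e_m\neq0$, the coefficient of $u^m$ in $\alpha_{g(u)}$ has order $sm$, with symbol $e_mh^{sm}$. This happens for infinitely many $m$. By (G3), however, all these orders are at most $2N-1$. So the degrees are unbounded and (a) holds.

Finally let $N=1$. All coefficients of $\alpha_{g(u)}$ then have order at most one, and that of $u$ is $D$. Expanding the logarithm gives
\begin{equation}
\label{STD}
\sigma_k(\ad Q_k)=\frac{(-1)^{k-1}}{k}\,h^k ,
\end{equation}
so there is a standard charge of every positive degree. This last argument uses only injectivity. Theorem \ref{TH2} is proved. \qed

\section{Conclusions}
\label{SEC6}

We have shown that, for injective Hermitian chains, a commuting tower of standard charges forces the structure that Shastry found for the Hubbard model. There is a Lax operator on an algebraic curve, and an $\mathrm{R}$-matrix that depends rationally on two points of this curve. The mechanism is the factorization (\ref{ALPHA}). A suitable exponential of the charges moves the left end of any operator by a bounded distance, and such an automorphism is a row of vertices. No boost operator and no difference property enter the argument.

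For primitive Hermitian chains the two usual definitions of integrability, by conservation laws and by the Yang-Baxter equation, are equivalent once sites may be grouped. The integrable Hamiltonians are the Hermitian points of the determinantal variety $\cU_{m_0}$. This answers the question raised in \cite{LEE} for this class.

Some questions are left open. Our argument gives no value for $m_0(n)$. We do not know whether exceptions in Theorem \ref{TH2}(c) actually occur. We have also not treated non-injective couplings, such as that of the chiral Potts chain, or the construction of an $\mathrm{R}$-matrix for non-Hermitian Hamiltonians.

\section*{Appendix A: Commutativity Analysis}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Proposition \ref{PROP}. By maximality $\fa$ is its own centralizer in $\cL$, since the Hermitian and anti-Hermitian parts of a centralizing element also centralize it. The task is to replace the infinitely many conditions $[\fa,Q]=0$ by finitely many.

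The field $\K=\C((t^{-1}))$ is contained in $\cS\cap\cA$. Let $\Sigma$ be a finite set of Hermitian elements of $\fa$ containing $H$, and let $\cR$ be the centralizer of $\ad\Sigma$ in $\cS$. It is a left vector space over $\K$. By (S1) the space $\sigma_0(\cR\cap\cB_0)$ has finite dimension. Choose $X_1,\dots,X_d\in\cR\cap\cB_0$ whose symbols form a basis of it. Removing symbols one after another, we can write every $X\in\cR$ uniquely as
\begin{equation}
\label{BASIS}
X=\sum_ik_iX_i,\qquad k_i\in\K,\qquad\ord X=\max_i\ord k_i .
\end{equation}
Fix $\Sigma$ so that $d$ is minimal. Enlarging $\Sigma$ does not change $\cR$, so $\cR$ commutes with all of $\ad\fa$, and hence with $\cA$. Thus $\cR$ is a finite-dimensional $\K$-algebra. Let $\fc\supset\fa$ be the centralizer of $\Sigma$ in $\cL$.

\medskip\noindent
{\it Step 1. There is a constant $c\geq1$ with $\ad\fc\subset\cR+\cB_c$.}

Let $\cV$ be the centralizer of $\ad\Sigma$ in $\cB$. The finite-dimensional spaces $\sigma_0(\cV\cap\cS^j_0)$ decrease with $j$, so they are constant for $j\geq c$. By Lemma \ref{LEM5} they then equal $\sigma_0(\cR\cap\cB_0)$.

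Let $X\in\cV\cap\Lambda_0$ have order $a\geq c$. Then $X\in\cS^a_a$, so $t^{-a}X\in\cV\cap\cS^a_0$. Hence some element of $\cR$ has the same symbol as $X$. Subtracting it lowers the order, and by (\ref{LOC}) we stay in $\cV\cap\Lambda_0$. We apply this repeatedly to $X=\ad Q$ with $Q\in\fc$.

\medskip\noindent
{\it Step 2. After increasing $c$, each $G\in\fa$ has a decomposition $\ad G=\hat G+\delta_G$, with $\hat G$ central in $\cR$ and $\delta_G\in\cB_c$.}

Start from the decomposition of Step 1. Since $\ad G$ commutes with $\cR$, the commutators $[\hat G,X_i]=-[\delta_G,X_i]$ have order at most $c$. The $\K$-linear map $\cR\to\cR^d$, $X\mapsto([X,X_i])_i$, has the centre of $\cR$ as its kernel. Fix a $\K$-linear section on its image. By (\ref{BASIS}) this section raises orders by a bounded amount. So $\hat G$ differs from a central element by a term whose order is bounded independently of $G$.

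\medskip\noindent
{\it Step 3. The algebra $\fa$ has finite codimension in $\fc$.}

Let $G\in\fa$ be Hermitian, let $Q\in\fc$, and put $E=[G,Q]\in\fc$. By (S3), $[\ad Q,\hat G]\in\cR$. Thus $\ad G$ commutes with both $\hat G$ and $[\ad Q,\hat G]$, and the Jacobi identity gives $[\ad E,\hat G]=0$.

Write $\ad E=\hat E+\delta_E$ as in Step 1. Since $\hat G$ is central in $\cR$, it commutes with $\hat E$ and therefore with $\delta_E$. Since $\ad G$ commutes with $\hat E$, we find
\begin{equation}
\ad[G,E]=[\ad G,\delta_E]=[\delta_G,\delta_E]\in\cB_{2c}.
\end{equation}
Thus $[G,[G,\fc]]\subset\cL_{2c}$.

By (\ref{FORM}) the operator $[G,\cdot\,]$ on $\fc$ is symmetric for a positive definite form, so it has the same kernel as its square. The two operators then have the same finite rank and the same image. Hence $[\fa,\fc]\subset\cL_{2c}$. If $Q\in\fc$ is orthogonal to $\cL_{2c}$, then
\[
\langle[G,Q],[G,Q]\rangle=\langle Q,[G,[G,Q]]\rangle=0
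\]
for every Hermitian $G\in\fa$. Such a $Q$ centralizes $\fa$ and so belongs to it.

\medskip\noindent
{\it Step 4. Conclusion.}

By (\ref{LOC}) there is a linear map $f\mapsto Q_f$ from $\xi\,\C[\xi]$ to $\cL$ with $f(t)-\ad Q_f\in\hE_0$. If $G\in\Sigma$ has degree $g$, then $\ad G$ commutes with $f(t)$, and therefore $[G,Q_f]\in\cL_g$. The requirement $Q_f\in\fc$ thus amounts to finitely many linear conditions on $f$. By Step 3 the same is true of the requirement $Q_f\in\fa$, which implies $f\in\Pi$. \qed

\section*{Appendix B: Examples}
\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}

$\bullet$ {\it Invertible couplings are primitive.}

Let $h=\sum_ie_i\otimes f_i$, where both $(e_i)$ and $(f_i)$ are bases of $\fg$. Injectivity is clear. Any $x,y\in\cT_1$ can be written as $x=(X\otimes1)h$ and $y=(1\otimes Y)h$, with linear maps $X,Y$ of $\fg$. The equation $h\circ x=y\circ h$ becomes
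\begin{equation}
\label{CENT}
[a,Xb]=[Ya,b]\qquad\text{for all }a,b\in\fg .
\end{equation}
Multiplying by $a$ and taking the trace gives $[a,Ya]=0$. Hence $Y$ preserves every Cartan subalgebra.

Take $a$ in such a subalgebra and let $b$ be a root vector for the root $\beta$. The component of (\ref{CENT}) along $b$ reads $\beta(Ya)=c_\beta\,\beta(a)$, with $c_\beta$ independent of $a$. The constants $c_\beta$ agree for two roots whose sum is a root, and for opposite roots, so they are all equal. Thus $Y$ is scalar on each Cartan subalgebra. Its eigenvectors are then dense in $\fg$, so $Y$ is scalar, and (\ref{CENT}) gives $X=Y$.

\medskip
$\bullet$ {\it The grouping of sites in Theorem \ref{TH1} is necessary.}

Take $n=4$ and place four Majorana operators $\gamma_j=(\gamma_{j,1},\dots,\gamma_{j,4})^T$ on each site. Let $K(z)=\sum_mK_mz^m$ be a matrix Laurent polynomial with $K(1/z)^T=-K(z)$. Through the Jordan-Wigner transformation it defines an element of $\cL$,
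\begin{equation}
Q_K=\frac{i}{4}\sum_{j,m}\gamma_j^TK_m\gamma_{j+m},\qquad[Q_K,Q_{K'}]=iQ_{[K,K']}.
\end{equation}
Let $H=Q_K$ with $K=(z-z^{-1})A+B$. Here $A$ is real and diagonal, with distinct nonzero entries. The matrix $B$ is real, antisymmetric and tridiagonal, with nonzero entries next to the diagonal.

This $H$ is injective, since the operators in each tensor factor of $h$ generate the full matrix algebra. The nested commutator $h^m$ corresponds to the top coefficient $A^m$. The operators $Q_{K^{2k+1}}$ are therefore commuting Hermitian standard charges, and Theorem \ref{TH1} applies.

If the block size could be one, (\ref{STD}) would give a standard charge of degree two. Commutation with $H$ preserves the fermion parity, and on even operators it preserves the number of Majorana factors. The quadratic part of that charge is then a charge $Q_X$, where $X$ has degree two and commutes with $K$. After rescaling, $X_2=A^2$ and $X_{-2}=-A^2$.

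The first basis vector is cyclic for $K$ over $\C[z^{\pm1}]$. Hence $X=\sum_{i=0}^3f_i(z)K^i$ with Laurent polynomials $f_i$. Since $1,A,A^2,A^3$ are linearly independent, the extreme coefficients cannot cancel. So each $f_i$ has degree at most $2-i$ in both $z$ and $z^{-1}$. It follows that $f_3=0$ and that $f_2$ is constant. The coefficient of $z^2$ gives $f_2=1$, while that of $z^{-2}$ gives $f_2=-1$. This chain therefore has a covering vertex model, but none of block size one.

\end{document}
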